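# A proof of Soare's low₂ conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lattice of computably enumerable (c.e.) supersets of any coinfinite low₂ c.e. set is isomorphic to the lattice $\mathcal E$ of all c.e. sets. This settles a conjecture of Soare and strengthens the theorem of Cholak, Downey and Greenberg on hyperhypersimple supersets. More generally, if $C$ is an infinite $\Sigma^0_2$ set that is c.e. in a low₂ set, then the intersections of c.e. sets with $C$ form a lattice isomorphic to $\mathcal E$. The isomorphism is $\Delta^0_3$, and this cannot be improved to $\Delta^0_2$. We also obtain a lattice-theoretic characterization of the low₂ degrees below $\mathbf 0'$.

## 1. Introduction

For a c.e. set $A$, let $\mathcal L(A)$ be the lattice of c.e. supersets of $A$. For any $C\subseteq\omega$, let
$$\mathcal E(C)=\{W\cap C: W\text{ is c.e.}\},$$
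so that $\mathcal E=\mathcal E(\omega)$. A star denotes the quotient modulo finite sets. The map $W\mapsto W\setminus A$ identifies $\mathcal L(A)$ with $\mathcal E(\overline A)$. A set $D$ is *low₂* if $D''\le_T\emptyset''$.

Soare's low₂ conjecture states that $\mathcal L^*(A)\cong\mathcal E^*$ for every coinfinite low₂ c.e. set $A$.

### Previous results

Let $A$ be coinfinite and c.e., and put $\mathrm{Fin}_A=\{e:W_e\setminus A\text{ is finite}\}$.

* Soare [14] proved that $\mathcal L^*(A)\cong\mathcal E^*$ if $A$ is low.
* Maass [10] proved that there is an effective isomorphism if and only if $\mathrm{Fin}_A$ is $\Sigma^0_2$.
* Cholak [1] obtained an isomorphism when $\mathrm{Fin}_A\le_T\emptyset''$ and $A$ has the outer splitting property.

These theorems do not cover all low₂ sets. Downey, Jockusch and Schupp [4] showed that some low₂ c.e. sets lack the outer splitting property, which each of the three hypotheses implies; see [2, §5].

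For an arbitrary coinfinite low₂ c.e. set $A$, Lachlan [8] proved that $A$ has a maximal superset. The strongest previous result is due to Cholak, Downey and Greenberg [3]: for every $\Sigma^0_3$ Boolean algebra $\mathcal B$, there is a c.e. set $H\supseteq A$ with $\mathcal L^*(H)\cong\mathcal B$. In the other direction, Shoenfield [12] proved that every c.e. degree that is not low₂ contains a coinfinite c.e. set with no maximal superset.

The conjecture was announced in [6, Theorem 1.8] as a theorem of Harrington, Lachlan, Maass and Soare. As explained in [3], no proof has appeared. It is treated as open in [2] and [3], and is still referred to as a conjecture in the September 2026 paper [15].

### New results

**Theorem A.** *If $A$ is a coinfinite low₂ c.e. set, then $\mathcal L(A)\cong\mathcal E$ and $\mathcal L^*(A)\cong\mathcal E^*$.*

This is the case $C=\overline A$ of the following theorem, in which $C$ need not be co-c.e.

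**Theorem B.** *Let $C$ be an infinite $\Sigma^0_2$ set that is c.e. in some low₂ set. There is a $\emptyset''$-computable bijection $\pi:C\to\omega$ such that $V\mapsto\pi[V]$ is an isomorphism from $\mathcal E(C)$ onto $\mathcal E$. Moreover, there are functions $f_0,f_1\le_T\emptyset''$ such that, for all $e$,*
$$\pi[W_e\cap C]=^*W_{f_0(e)}\qquad\text{and}\qquad \pi^{-1}[W_e]=^*W_{f_1(e)}\cap C.$$

Below $\mathbf 0'$, the low₂ hypothesis is exactly what is needed.

**Theorem C.** *For $D\le_T\emptyset'$, the following are equivalent.*

1. *$D$ is low₂.*
2. *$\mathcal E^*(C)\cong\mathcal E^*$ for every infinite set $C$ that is c.e. in $D$.*
3. *$\mathcal E^*(C)$ has a coatom for every infinite set $C\equiv_T D$.*

**Corollary D.**

(a) *If $A$ is a coinfinite low₂ c.e. set and $G$ is any c.e. set, then there is a c.e. set $H\supseteq A$ with $\mathcal L^*(H)\cong\mathcal L^*(G)$.*

(b) *A c.e. degree is low₂ if and only if $\mathcal L^*(A)\cong\mathcal E^*$ for every coinfinite c.e. set $A$ in it.*

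Lachlan [9] showed that every $\Sigma^0_3$ Boolean algebra is isomorphic to $\mathcal L^*(G)$ for some c.e. set $G$. Thus the main theorem of [3] is a special case of Corollary D(a).

### The method

We work on two sides, $C$ and $\omega$. On each side an opponent, Red, enumerates the sets $W_e$. We, Blue, enumerate partners for Red's sets on the other side. Corresponding Boolean combinations must be both finite or both infinite.

We use several known ideas. Moving balls on a tree, emptying states that Red empties, and acting to refute inconsistent guesses come from the $\Delta^0_3$ automorphism method of Cholak [1] and Harrington and Soare [6]. Comparing states by "more red sets and fewer blue sets" goes back to Soare [13]. From [3] we take the notion of a true ball and the use of the recursion theorem to guess answers to $\Pi^0_2(A)$ questions about the construction. Both build on Lachlan [8].

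The obstacle identified in [3] is that Red can move a ball out of a desired state while Blue waits for evidence that the ball lies outside $A$. We avoid it with three ingredients.

1. We never ask for a supply of balls in an exact state. We ask only for true balls lying in *at least* certain red sets and *at most* certain blue sets. Red's moves cannot destroy such a supply.
2. Blue's moves could destroy it. To prevent this, each blue set is enumerated with a computable delay that is guessed on the tree. A sufficient delay exists because low₂ sets compute no dominant function.
3. The guesses at each node define a finite zero-sum game, which dictates Blue's moves. The supplies just described suffice to show that the values of positions are preserved along the true path (Lemma 6.7).

## 2. Preliminaries

We identify $n$ with $\{0,\dots,n-1\}$. We use the convention that $\varphi_{e,s}(x){\downarrow}=y$ implies $y<s$.

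A *node* is an element of $\omega^{<\omega}$, and $\lambda$ is the empty node. We write $\alpha\preceq\beta$ if $\alpha$ is an initial segment of $\beta$. We write $\alpha<_L\beta$ if the nodes are incomparable and $\alpha$ is smaller at their first difference. Put
$$\alpha\le\beta\iff \alpha\preceq\beta\ \text{ or }\ \alpha<_L\beta .$$
This is the lexicographic order. For each $x$, it well-orders the nodes of length at most $x$.

The three lemmas in this section are standard.

**Lemma 2.1.** *For every $\Sigma^0_2$ set $C$ there is a uniformly computable sequence of sets $(C_s)$ such that:*

(a) *each $x\in C$ belongs to $C_s$ for almost all $s$;*

(b) *for each $x$, there are infinitely many $s$ with $C_s\cap x\subseteq C$.*

*Proof.* If $C=\overline A$ with $A$ c.e., take $C_s=\overline{A_s}$. In general, write $C=W_e^{\emptyset'}$ and let $a_0,a_1,\dots$ be an injective computable enumeration of $\emptyset'$. Let $\sigma_s$ be the first $a_s$ bits of the characteristic function of $\{a_0,\dots,a_s\}$, and put $C_s=W^{\sigma_s}_{e,s}$.

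Every initial segment of $\emptyset'$ is an initial segment of almost every $\sigma_s$, which gives (a). There are infinitely many $s$ such that $a_t>a_s$ for all $t>s$. For such $s$, the string $\sigma_s$ is an initial segment of $\emptyset'$, so $C_s\subseteq C$. ∎

**Lemma 2.2.** *If $D$ is low₂ and $F\le_T D$ is a total function, then there is a nondecreasing computable function $h$ with $F(j)<h(j)$ for infinitely many $j$.*

*Proof.* Otherwise $F$ dominates every computable function. By Martin's theorem [11], any $D$ that computes such a function satisfies $\emptyset''\le_T D'$. Then $\emptyset'''\le_T D''\le_T\emptyset''$, which is impossible. ∎

**Lemma 2.3.** *From a $\Sigma^0_3$ index of a relation $Q\subseteq\omega^{<\omega}\times\omega$, one can compute an index of a total computable sequence of nodes $(\delta_s)$, with $|\delta_s|=s$, that has the following property. If $\forall\alpha\,\exists d\ Q(\alpha,d)$, then there is a $\emptyset''$-computable sequence of nodes $(\alpha_n)$, with $\alpha_0=\lambda$, such that for every $n$:*

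(a) *$\alpha_n\preceq\delta_s$ for infinitely many $s$, and $\delta_s<_L\alpha_n$ for only finitely many $s$;*

(b) *$\alpha_{n+1}$ is obtained by appending to $\alpha_n$ a single number $\langle d,w\rangle$ such that $Q(\alpha_n,d)$.*

*Proof.* Effectively find uniformly c.e. sets $N(\alpha,o)$, with finite approximations $N_s(\alpha,o)$, such that
$$Q(\alpha,d)\iff \exists w\ \big(N(\alpha,\langle d,w\rangle)\text{ is infinite}\big).$$
Suppose $n<s$ and $\alpha=\delta_s{\restriction}n$ has been defined. Let $\delta_s(n)$ be the least $o<s$ such that
$$|N_s(\alpha,o)|>|\{t<s:\alpha^\frown o\preceq\delta_t\}|.$$
If there is no such $o$, let $\delta_s(n)=s$.

Define $\alpha_{n+1}=\alpha_n{}^\frown o$, where $o$ is least such that $N(\alpha_n,o)$ is infinite. Each $o'<o$ is chosen at $\alpha_n$ only finitely often. If $\alpha_n\preceq\delta_s$ for infinitely many $s$, then $o$ is chosen at $\alpha_n$ infinitely often. So (a) follows by induction, and (b) is immediate. ∎

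We call $(\alpha_n)$ the *true path*. A node $\alpha$ is *visited* at stage $s$ if $\alpha\preceq\delta_s$.

## 3. A finite game

An *$n$-state* is a pair $(r,b)$ of subsets of $n$. If $m\le n$, then every $m$-state is also an $n$-state.

Let $p$ be a rational-valued function on the $n$-states. Informally, Red may enlarge $r$, Blue may enlarge $b$, and Blue receives the payoff $p$ of the limiting state. Formally, a rational-valued function $v$ on the $n$-states is a *value function* for $p$ if the following hold at every $n$-state $(r,b)$. Here $r'$ and $b'$ range over subsets of $n$.

* **(V1)** If $r'\supseteq r$ and $b'\supseteq b$, then $v(r,b')\le v(r,b)\le v(r',b)$.
* **(V2)** If $p(r,b)<v(r,b)$, then $v(r,b')=v(r,b)$ for some $b'\supsetneq b$.
* **(V3)** If $p(r,b)>v(r,b)$, then $v(r',b)=v(r,b)$ for some $r'\supsetneq r$.

**Lemma 3.1.**

(a) *Every $p$ has a unique value function $v$, and $v$ can be computed from $p$.*

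(b) *The value function for $(r,b)\mapsto-p(b,r)$ is $(r,b)\mapsto-v(b,r)$.*

(c) *Let $m\le n$, let $q$ be a function on the $m$-states with value function $u$, and let $T:\mathbb Q\to\mathbb Q$ be nondecreasing. If $q(r\cap m,b\cap m)=T(p(r,b))$ for all $n$-states $(r,b)$, then $u(r\cap m,b\cap m)=T(v(r,b))$ for all $n$-states $(r,b)$.*

*Proof.* (a) Use downward induction on $|r|+|b|$. Suppose that $v$ has been defined, and satisfies (V1)–(V3), at all larger states. Put
$$L=\max_{b'\supsetneq b}v(r,b'),\qquad U=\min_{r'\supsetneq r}v(r',b),$$
where $\max\emptyset=-\infty$ and $\min\emptyset=+\infty$. For $r'\supsetneq r$ and $b'\supsetneq b$, the induction hypothesis gives $v(r,b')\le v(r',b')\le v(r',b)$. Hence $L\le U$.

The conditions at $(r,b)$ say that $L\le v(r,b)\le U$, that $v(r,b)=L$ if $p(r,b)<v(r,b)$, and that $v(r,b)=U$ if $p(r,b)>v(r,b)$. Exactly one number satisfies them, namely the point of $[L,U]$ nearest to $p(r,b)$.

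(b) The transformation preserves (V1) and interchanges (V2) and (V3).

(c) The function $T\circ v$ is a value function for $T\circ p$, because $T$ is nondecreasing and $T(t)<T(t')$ implies $t<t'$. The function $(r,b)\mapsto u(r\cap m,b\cap m)$ is also a value function for $T\circ p$. Indeed, (V1) is clear. If $b'$ witnesses (V2) for $u$ at $(r\cap m,b\cap m)$, then $b\cup b'$ witnesses it at $(r,b)$, and (V3) is similar. By uniqueness, the two functions are equal. ∎

## 4. Guesses

For each *side* $i\in\{0,1\}$, fix an infinite $\Sigma^0_2$ set $C^i$ that is c.e. in a low₂ set $D^i$. Fix an approximation $(C^i_s)$ as in Lemma 2.1. For Theorem B we will take $C^0=C$ and $C^1=\omega$.

A pair $(x,s)$ is *$i$-true* if
$$x\le s,\qquad x\in C^i,\qquad C^i_s\cap x\subseteq C^i.$$
The set of $i$-true pairs is c.e. in $D^i$. For each $x\in C^i$, there are infinitely many $s$ such that $(x,s)$ is $i$-true.

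A set of pairs is *abundant* if its members have infinitely many different first coordinates.

### 4.1. Correct guesses

We will enumerate a set $X^i_\beta$ for each side $i$ and each node $\beta\ne\lambda$. An *enumeration* is a total computable function that lists, for each stage, the finitely many triples $(i,\beta,x)$ such that $x$ is put into $X^i_\beta$ at that stage. We choose the coding so that every total computable function is an enumeration.

In this subsection the enumeration is arbitrary. Let $X^i_{\beta,s}$ be the set of numbers put into $X^i_\beta$ *before* stage $s$. Define
$$R_s(x)=\{e:x\in W_{e,s}\},\qquad B^i_{\alpha,s}(x)=\{e<|\alpha|:x\in X^i_{\alpha\restriction(e+1),\,s}\}.$$
Let $R(x)$ and $B^i_\alpha(x)$ be the unions of these sets over $s$.

For $|\alpha|=n$, $r\subseteq n+1$ and $b\subseteq n$, define the set of *residents*
$$Z^i_\alpha(r,b)=\{x\in C^i: R(x)\cap(n+1)=r\ \text{ and }\ B^i_\alpha(x)=b\}$$
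and the *supply*
$$S^i_\alpha(r,b)=\{(x,s): (x,s)\text{ is }i\text{-true},\ \ r\subseteq R_s(x),\ \ B^i_{\alpha,s}(x)\subseteq b\}.$$
These definitions involve $n+1$ red sets but only $n$ blue sets.

An *$n$-guess* is a tuple $(P^0,P^1,k,g)$, where $k,g\in\omega$ and each $P^i$ is a set of pairs $(r,b)$ with $r\subseteq n+1$ and $b\subseteq n$. It is *correct at $\alpha$*, where $|\alpha|=n$, if the following hold for both sides $i$ and all such pairs $(r,b)$.

* **(G1)** $\varphi_g$ is total.
* **(G2)** If $(r,b)\in P^i$, then every element of $Z^i_\alpha(r,b)$ is less than $k$.
* **(G3)** If $(r,b)\notin P^i$, then $Z^i_\alpha(r,b)$ has an element $\ge n$, and $S^i_\alpha(r,b)$ is abundant.
* **(G4)** If $S^i_\alpha(r,b)$ is abundant, then so is $\{(x,s)\in S^i_\alpha(r,b):\varphi_{g,s}(x){\uparrow}\}$.

**Lemma 4.1.** *For every enumeration and every node $\alpha$, some guess is correct at $\alpha$. Correctness is decidable by $\emptyset''$, uniformly in the guess, the node, and an index of the enumeration.*

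*Proof.* Let $P^i$ be the set of pairs $(r,b)$ for which $Z^i_\alpha(r,b)$ is finite. Let $k$ exceed all elements of these finitely many finite sets. Then (G2) holds.

If $x\in Z^i_\alpha(r,b)$, then $(x,s)\in S^i_\alpha(r,b)$ for every sufficiently large $s$ such that $(x,s)$ is $i$-true. So an infinite set of residents gives an abundant supply, and (G3) holds.

Consider an abundant supply $S=S^i_\alpha(r,b)$. Since $S$ is c.e. in $D^i$, there is a $D^i$-computable sequence of pairs $(x_j,s_j)\in S$ with $x_j\ge j$. By Lemma 2.2, there is a nondecreasing computable function $h_S$ such that, for infinitely many $j$,
$$s_j<h_S(j)\le h_S(x_j).$$
Let $g$ be an index for the pointwise maximum of the finitely many functions $h_S$, taken over both sides. If $s_j<h_S(x_j)$, then $\varphi_{g,s_j}(x_j){\uparrow}$ by our convention. This gives (G1) and (G4).

For the second assertion, (G1) is $\Pi^0_2$. The sets $Z^i_\alpha(r,b)$ are uniformly $\Sigma^0_2$, so the statements about them in (G2) and (G3) are $\Pi^0_2$ and $\Sigma^0_2$ respectively. Each abundance statement is $\Pi^0_2(D^i)$ for a single $i$, and so is uniformly decidable by $(D^i)''\le_T\emptyset''$. Correctness is a finite Boolean combination of these statements. ∎

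### 4.2. The game at a node

The definitions in this subsection do not depend on an enumeration.

Number the $n$-guesses effectively by all the natural numbers, uniformly in $n$. A node $\beta$ of length $n+1$ with last entry $\langle d,w\rangle$ *carries* the $d$th $n$-guess, which we denote by $(P^0_\beta,P^1_\beta,k_\beta,g_\beta)$. For any node $\beta$, put
$$K_\beta=\max\big(\{|\beta|\}\cup\{k_\gamma:\lambda\ne\gamma\preceq\beta\}\big).$$

We define payoff functions $p^i_\beta$ on the $|\beta|$-states. Let $p^0_\lambda(\emptyset,\emptyset)=0$. If $|\beta|=n+1$ and $\alpha=\beta{\restriction}n$, use the first applicable clause:
$$
p^0_\beta(r,b)=
\begin{cases}
p^0_\alpha(r\cap n,b\cap n)&\text{if this number is nonzero},\\
1/(n+1)&\text{if }(r,b\cap n)\in P^0_\beta,\\
-1/(n+1)&\text{if }(b,r\cap n)\in P^1_\beta,\\
0&\text{otherwise.}
\end{cases}
$$
Put $p^1_\beta(r,b)=-p^0_\beta(b,r)$. Let $v^i_\beta$ be the value function for $p^i_\beta$.

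The state $(r,b)$ on one side corresponds to $(b,r)$ on the other. A positive payoff on side $i$ records a guess that the state has only finitely many residents on side $i$. A negative payoff records the same guess about the corresponding state on the other side, so Blue should avoid it.

Let $T_0$ be the zero function. For $m\ge1$, let $T_m(t)=t$ if $|t|\ge1/m$, and let $T_m(t)=0$ otherwise. Each $T_m$ is nondecreasing, and $T_m(0)=0$.

In the following list, the statements about $p$ are immediate from the definition. The statements about $v$ then follow from Lemma 3.1.

* **(P1)** $p^{1-i}_\beta(b,r)=-p^i_\beta(r,b)$ and $v^{1-i}_\beta(b,r)=-v^i_\beta(r,b)$.
* **(P2)** If $\alpha\preceq\beta$ and $|\alpha|=m$, then
$$p^i_\alpha(r\cap m,b\cap m)=T_m(p^i_\beta(r,b)),\qquad v^i_\alpha(r\cap m,b\cap m)=T_m(v^i_\beta(r,b)).$$
* **(P3)** If $p^i_\beta(r,b)>0$, then $(r\cap(m+1),b\cap m)\in P^i_{\beta\restriction(m+1)}$ for some $m<|\beta|$.
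* **(P4)** If $|\beta|=n+1$ and $p^i_\beta(r,b)=0$, then $(r,b\cap n)\notin P^i_\beta$.

## 5. The construction

We first describe how to produce an enumeration from any computable sequence of nodes $(\delta_s)$ with $|\delta_s|=s$. The two sides are run separately, using the same sequence. Fix a side $i$.

**Places.** Each node $\beta$ has finitely many *places*:

* one *trap* $(\beta,r,b)$ for each $|\beta|$-state $(r,b)$ with $v^i_\beta(r,b)>0$;
* one further place, the *floor* of $\beta$.

Order all places first by their nodes, using $\le$, and then in a fixed effective way within each node.

**Balls.** Every number $x$ is a *ball*, whether or not it lies in $C^i$. From stage $x$ onward, it occupies a place at some node $\gamma$ and has a *label* $b\subseteq|\gamma|$. Its *position* at a moment during stage $s$ is the $|\gamma|$-state
$$(R_s(x)\cap|\gamma|,\ b).$$
A place may hold several balls. The label lists the blue sets into which we currently intend to put the ball.

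**Stage $s$.** Perform the following steps in order.

**Step 1 (placing and resetting).** Put ball $s$ on the floor of $\delta_s$ with the empty label. Then consider each ball $x<s$ that is at a node $\gamma$ with $\delta_s<_L\gamma$. Let $j$ be the length of the longest common initial segment of $\delta_s$ and $\gamma$. Move $x$ to the floor of $\delta_s{\restriction}x$, and replace its label $b$ by $b\cap j$.

**Step 2 (trapping).** Consider, in increasing order, the traps at nodes visited at stages $\le s$. For each such trap $\tau=(\beta,r,b)$, consider the balls $x$ with $K_\beta\le x\le s$ in increasing order. Move $x$ to $\tau$ and give it the label $b$ if all of the following hold:

* **(T1)** $\tau$ is strictly smaller than the current place of $x$;
* **(T2)** $r\subseteq R_s(x)$ and $B^i_{\beta,s}(x)\subseteq b$;
* **(T3)** no ball $y<x$ currently in $\tau$ belongs to $C^i_s$.

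**Step 3 (playing).** Consider each ball $x\le s$. Let $\gamma$ be its node and $(r,b)$ its position. While $p^i_\gamma(r,b)<v^i_\gamma(r,b)$, replace the label $b$ by the first $b'\supsetneq b$, in a fixed effective order, with $v^i_\gamma(r,b')=v^i_\gamma(r,b)$. Such a label exists by (V2). The loop ends because labels are subsets of $|\gamma|$.

**Step 4 (delayed enumeration).** Consider each ball $x\le s$, with node $\gamma$ and label $b$. For each $e\in b$, let $\beta=\gamma{\restriction}(e+1)$, and put $x$ into $X^i_\beta$ if $\varphi_{g_\beta,s}(x){\downarrow}$.

Every stage is finite and effective, whatever guesses the nodes carry.

**Choosing the sequence $(\delta_s)$.** For $c\in\omega$, let $Q_c(\alpha,d)$ be the statement:

> $\varphi_c$ is total, and the $d$th $|\alpha|$-guess is correct at $\alpha$ for the enumeration $\varphi_c$.

By Lemma 4.1, this relation is decidable by $\emptyset''$, and hence is $\Sigma^0_3$, uniformly in $c$. Apply Lemma 2.3 to $Q_c$, and run the construction on both sides with the resulting sequence $(\delta_s)$. This produces an enumeration $\varphi_{\theta(c)}$, where $\theta$ is computable and $\varphi_{\theta(c)}$ is total for every $c$.

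By the recursion theorem, fix $c$ with $\varphi_c=\varphi_{\theta(c)}$. From now on we consider only this run of the construction. Since $\varphi_c$ is total, Lemma 4.1 gives $\forall\alpha\,\exists d\ Q_c(\alpha,d)$. Hence the true path $(\alpha_n)$ exists, and

> for every $n$, the guess carried by $\alpha_{n+1}$ is correct at $\alpha_n$ for the enumeration actually produced.

## 6. Verification

We abbreviate the subscript $\alpha_n$ to $n$, writing $p^i_n$, $v^i_n$, $S^i_n$, $Z^i_n$ and $B^i_n$. For an $n$-state $(r,b)$, put
$$Y^i_n(r,b)=\{x\in C^i:R(x)\cap n=r\ \text{ and }\ B^i_n(x)=b\}.$$
Our goal is to show that $Y^0_n(r,b)$ is infinite if and only if $Y^1_n(b,r)$ is infinite. Each lemma below holds for both sides $i$.

### 6.1. Movement of balls

**Lemma 6.1.**

(a) *Ball $x$ occupies only nodes of length at most $x$. Every move strictly decreases its place, and it moves only finitely often.*

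(b) *At any moment, if $x$ is at a node $\gamma$, $e<|\gamma|$, and $x$ has already been put into $X^i_{\gamma\restriction(e+1)}$, then $e$ belongs to the label of $x$.*

*Proof.* (a) Step 1 puts $x$ at nodes of length $x$, and Step 2 requires $|\beta|\le K_\beta\le x$. If $\delta_s<_L\gamma$ and $|\gamma|\le x$, then $\delta_s{\restriction}x<_L\gamma$. So moves in Step 1 decrease the place. Moves in Step 2 do so by (T1). Finally, the places at nodes of length at most $x$ are well-ordered.

(b) When $x$ is first placed, it lies in no set $X^i_\beta$. Step 2 preserves the assertion by (T2), and Steps 3 and 4 clearly preserve it.

Suppose Step 1 moves $x$ from $\gamma$ to $\gamma'$, and let $j$ be as in that step. For $e<j$, nothing relevant changes. For $j\le e<|\gamma'|$, every node extending $\gamma'{\restriction}(e+1)$ lies to the left of $\gamma$. By (a), $x$ has never previously been at such a node. So it has not been put into $X^i_{\gamma'\restriction(e+1)}$. ∎

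After the last move of a ball, both coordinates of its position can only grow. So each ball has a *final* place, node and position.

**Lemma 6.2.** *Suppose $x$ has final node $\gamma$ and final position $(r,b)$. Then $p^i_\gamma(r,b)\ge v^i_\gamma(r,b)$. If moreover $x\in C^i$ and $\alpha_n\preceq\gamma$, then $x\in Y^i_n(r\cap n,b\cap n)$.*

*Proof.* The inequality is ensured by Step 3. Suppose $\alpha_n\preceq\gamma$. Clearly $R(x)\cap n=r\cap n$. Lemma 6.1(b) gives $B^i_n(x)\subseteq b\cap n$. The reverse inclusion follows from Step 4, since by (G1) the function $\varphi_{g_\beta}$ is total for every $\beta\ne\lambda$ on the true path. ∎

**Lemma 6.3.** *Fix $n$. Only finitely many elements of $C^i$ ever occupy a place at a node $\le\alpha_n$. Almost every element of $C^i$ has a final node extending $\alpha_n$.*

*Proof.* Suppose a ball $x>n$ occupies the floor of a node $\le\alpha_n$. That node is $\delta_s{\restriction}x$ for some $s\ge x$. It is longer than $\alpha_n$, so $\delta_s<_L\alpha_n$. There are only finitely many such $s$. Hence only finitely many balls ever occupy floors of nodes $\le\alpha_n$.

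Only finitely many nodes $\le\alpha_n$ are ever visited, so only finitely many traps at such nodes are ever used. We show by induction along these traps that each receives only finitely many elements of $C^i$.

Suppose $\tau$ is the least one that receives infinitely many. A ball that leaves $\tau$ goes to a smaller trap or to the floor of a node $\le\alpha_n$. So only finitely many elements of $C^i$ ever leave $\tau$, and some $y\in C^i$ stays in $\tau$ forever. By Lemma 2.1(a), $y\in C^i_s$ for almost all $s$. From some stage on, (T3) therefore prevents every ball greater than $y$ from entering $\tau$. This is a contradiction, and the first assertion follows.

No ball has a final node $\gamma$ with $\alpha_n<_L\gamma$, since Step 1 would move it at a later visit to $\alpha_n$. The second assertion now follows from the first. ∎

### 6.2. Values along the true path

**Lemma 6.4.** *If $p^i_n(r,b)>0$, then every element of $Y^i_n(r,b)$ is less than $K_{\alpha_n}$.*

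*Proof.* By (P3), there is $m<n$ with $(r\cap(m+1),b\cap m)\in P^i_{\alpha_{m+1}}$. We have
$$Y^i_n(r,b)\subseteq Z^i_m(r\cap(m+1),b\cap m).$$
By (G2), every element of the latter set is less than $k_{\alpha_{m+1}}\le K_{\alpha_n}$. ∎

The next lemma is the purpose of the traps. If Blue could keep a large element of $C^i$ in a winning position, then it would refute a correct guess.

**Lemma 6.5.** *If $(r,b)$ is an $n$-state and $v^i_n(r,b)>0$, then $S^i_n(r,b)$ is not abundant.*

*Proof.* Consider the trap $\tau=(\alpha_n,r,b)$. We first show that it is not the final place of any $y\in C^i$.

Suppose it is. Then $y\ge K_{\alpha_n}$. When $y$ enters $\tau$, its position is $(r',b)$ for some $r'\supseteq r$, and this has positive value by (V1). Afterwards the position changes only through growth of the first coordinate or through Step 3. Neither decreases the value. By Lemma 6.2, the final position $(r^*,b^*)$ satisfies
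$$p^i_n(r^*,b^*)\ge v^i_n(r^*,b^*)>0\qquad\text{and}\qquad y\in Y^i_n(r^*,b^*).$$
This contradicts Lemma 6.4.

Let $F$ be the set of elements of $C^i$ that ever occupy a place at a node $\le\alpha_n$. It is finite by Lemma 6.3, and none of its elements has final place $\tau$. So there is a stage $t$ after which $\tau$ never contains an element of $C^i$. Take $t$ large enough that $\alpha_n$ has been visited by stage $t$.

Suppose $S^i_n(r,b)$ is abundant. Choose a member $(x,s)$ with $x>t$, $x\ge K_{\alpha_n}$ and $x\notin F$. Since $s\ge x$, Step 2 of stage $s$ considers $x$ for $\tau$. At that moment:

* (T1) holds because $x\in C^i\setminus F$.
* (T2) holds because $(x,s)\in S^i_n(r,b)$.
* (T3) holds because $(x,s)$ is $i$-true: every $y<x$ in $C^i_s$ lies in $C^i$, and so is not in $\tau$.

Thus $x$ enters $\tau$, contradicting $x\notin F$. ∎

The next lemma is the purpose of the delays.

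**Lemma 6.6.** *Let $r\subseteq n$ and $b\subseteq n+1$. If $p^i_n(r,b\cap n)=0$, then $S^i_{n+1}(r,b)$ is abundant.*

*Proof.* We first show that, for all $m$, $r'\subseteq m+1$ and $b'\subseteq m$,
$$S^i_m(r',b')\text{ is abundant}\ \Longrightarrow\ S^i_{m+1}(r',b')\text{ is abundant}.\tag{1}$$
Let $g=g_{\alpha_{m+1}}$. If $\varphi_{g,s}(x){\uparrow}$, then Step 4 has not put $x$ into $X^i_{\alpha_{m+1}}$ before stage $s$. Hence
$$\{(x,s)\in S^i_m(r',b'):\varphi_{g,s}(x){\uparrow}\}\subseteq S^i_{m+1}(r',b'),$$
and (1) follows from (G4).

If $n=0$, then $r=\emptyset$. The supply $S^i_0(\emptyset,\emptyset)$ consists of all $i$-true pairs, and is abundant because $C^i$ is infinite. By (1), $S^i_1(\emptyset,\emptyset)$ is abundant.

If $n>0$, then (P4) and (G3) show that $S^i_{n-1}(r,b\cap(n-1))$ is abundant. Applying (1) twice shows that $S^i_{n+1}(r,b\cap(n-1))$ is abundant.

In either case we have found an abundant subset of $S^i_{n+1}(r,b)$. ∎

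We now combine the last two lemmas.

**Lemma 6.7 (preservation of values).** *If $j\le n$ and $(r,b)$ is a $j$-state, then $v^i_n(r,b)=v^i_j(r,b)$.*

*Proof.* It suffices to show that $v^i_{n+1}(r,b)=v^i_n(r,b)$ for every $n$, every $n$-state $(r,b)$, and both sides $i$.

By (P2), $v^i_n(r,b)=T_n(v^i_{n+1}(r,b))$. So equality can fail only if $v^i_n(r,b)=0\ne v^i_{n+1}(r,b)$. Suppose this happens. By (P1), after exchanging the sides and the two coordinates if necessary, we may assume that $v^i_{n+1}(r,b)>0$. Then the set
$$\Gamma=\{(r,b): r\subseteq n,\ \ b\subseteq n+1,\ \ v^i_n(r,b\cap n)=0<v^i_{n+1}(r,b)\}$$
is nonempty. Choose $(r,b)\in\Gamma$ with $|r|+|b|$ as large as possible.

*Case 1: $p^i_n(r,b\cap n)<0$.* Then $p^i_{n+1}(r,b)<0<v^i_{n+1}(r,b)$. By (V2) at level $n+1$, there is $b'\supsetneq b$ with $v^i_{n+1}(r,b')=v^i_{n+1}(r,b)$. By (P2), $v^i_n(r,b'\cap n)=v^i_n(r,b\cap n)=0$. So $(r,b')\in\Gamma$, contradicting maximality.

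*Case 2: $p^i_n(r,b\cap n)>0$.* By (V3) at level $n$, there is $r'$ with $r\subsetneq r'\subseteq n$ and $v^i_n(r',b\cap n)=0$. By (V1), $v^i_{n+1}(r',b)\ge v^i_{n+1}(r,b)>0$. So $(r',b)\in\Gamma$, contradicting maximality.

*Case 3: $p^i_n(r,b\cap n)=0$.* By Lemma 6.6, $S^i_{n+1}(r,b)$ is abundant. Since $v^i_{n+1}(r,b)>0$, this contradicts Lemma 6.5. ∎

### 6.3. Matching the states

**Lemma 6.8.** *At any moment, if a ball has position $(r,b)$ at a node extending $\alpha_n$, then $v^i_n(r\cap n,b\cap n)\ge0$.*

*Proof.* We use induction on the changes to the ball's place and position, simultaneously for all $n$.

When the ball is first placed, its label is empty. By (V1) and Lemma 6.7,
$$v^i_n(r\cap n,\emptyset)\ge v^i_n(\emptyset,\emptyset)=v^i_0(\emptyset,\emptyset)=0.$$

Growth of $r$ preserves the assertion by (V1). Step 3 leaves the value at the ball's node unchanged, and so preserves the assertion by (P2). After a move in Step 2, the value at the ball's new node is positive, so the assertion holds by (P2).

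Finally, suppose Step 1 moves the ball from $\gamma$ to $\gamma'$, and let $j$ be as in that step. If the old position is $(r,b)$, then the new one is $(r',b\cap j)$, where $r'\cap j=r\cap j$. Suppose $\alpha_n\preceq\gamma'$. If $n\le j$, then $\alpha_n\preceq\gamma$ and the restriction of the position to $n$ is unchanged. If $n>j$, then $\alpha_j\preceq\gamma$. In this case (V1), Lemma 6.7 and the induction hypothesis give
$$v^i_n(r'\cap n,b\cap j)\ \ge\ v^i_n(r\cap j,b\cap j)\ =\ v^i_j(r\cap j,b\cap j)\ \ge\ 0.$$
This covers all possible changes. ∎

**Lemma 6.9.** *If $p^i_n(r,b)\ne0$, then $Y^i_n(r,b)$ is finite.*

*Proof.* For positive payoff, this is Lemma 6.4.

By Lemma 6.3, almost every $x\in C^i$ has a final node $\gamma\succeq\alpha_n$. Let $(r^*,b^*)$ be the final position of such an $x$. By Lemma 6.2, $x\in Y^i_n(r^*\cap n,b^*\cap n)$ and $p^i_\gamma(r^*,b^*)\ge v^i_\gamma(r^*,b^*)$. Applying $T_n$, and using (P2) and Lemma 6.8, we get
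$$p^i_n(r^*\cap n,b^*\cap n)\ge v^i_n(r^*\cap n,b^*\cap n)\ge0.$$
So only finitely many numbers lie in sets $Y^i_n(r,b)$ with negative payoff. ∎

**Proposition 6.10.** *For every $m$-state $(r,b)$, the set $Y^0_m(r,b)$ is infinite if and only if $Y^1_m(b,r)$ is infinite.*

*Proof.* Suppose $Y^i_m(r,b)$ is infinite, and let $n\ge m$. By the pigeonhole principle, there is an $(n+1)$-state $(r',b')$ with $r'\cap m=r$ and $b'\cap m=b$ such that $Y^i_{n+1}(r',b')$ is infinite.

By Lemma 6.9, $p^i_{n+1}(r',b')=0$. By (P1), $p^{1-i}_{n+1}(b',r')=0$. By (P4) and (G3), the set $Z^{1-i}_n(b',r'\cap n)$ has an element $\ge n$. This set is contained in $Y^{1-i}_m(b,r)$. Since $n$ was arbitrary, $Y^{1-i}_m(b,r)$ is infinite. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** Take $C^0=C$ and $C^1=\omega$. Define the *$n$-type* of $x\in C^0$ to be $(R(x)\cap n,\,B^0_n(x))$, and the $n$-type of $y\in C^1$ to be $(B^1_n(y),\,R(y)\cap n)$. By Proposition 6.10, each $n$-type occurs infinitely often on one side if and only if it does on the other.

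We build a bijection $\pi:C^0\to C^1$ by matching one pair at each step. At step $t$, let $i=t\bmod 2$, and let $x$ be the least unmatched element of $C^i$. Find the greatest $n\le t$ such that some unmatched element of $C^{1-i}$ has the same $n$-type as $x$. Such an $n$ exists, since $n=0$ qualifies. Match $x$ with the least such element.

Given $\alpha_t$, the questions asked at step $t$ are $\Sigma^0_2$. Since the true path is $\emptyset''$-computable, so is $\pi$.

Fix $n$. Suppose $t\ge n$ and the $n$-type of the element $x$ chosen at step $t$ occurs infinitely often on its side. Then that type occurs infinitely often on the other side, so $x$ is matched with an element of the same $n$-type. There are finitely many $n$-types, so this applies at all but finitely many steps. Hence $\pi$ preserves the $n$-type of almost every element. Taking $n=e+1$ gives
$$\pi[W_e\cap C]=^*X^1_{\alpha_{e+1}},\qquad \pi^{-1}[W_e]=^*X^0_{\alpha_{e+1}}\cap C.$$

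The sets $X^i_{\alpha_{e+1}}$ are c.e., and $\emptyset''$ computes indices for them. This gives $f_0$ and $f_1$. The family $\mathcal E(C)$ is closed under finite changes within $C$, and $\mathcal E$ is closed under finite changes. So $\pi$ carries $\mathcal E(C)$ into $\mathcal E$, and $\pi^{-1}$ carries $\mathcal E$ into $\mathcal E(C)$. Therefore $\pi$ induces an isomorphism $\mathcal E(C)\cong\mathcal E$. Being a bijection, it also induces an isomorphism $\mathcal E^*(C)\cong\mathcal E^*$. ∎

**Proof of Theorem A.** The set $\overline A$ is infinite, $\Pi^0_1$, and computable in the low₂ set $A$. Apply Theorem B to $C=\overline A$, and identify $\mathcal L(A)$ with $\mathcal E(\overline A)$. ∎

**Proof of Theorem C.** Every set that is c.e. in $D\le_T\emptyset'$ is $\Sigma^0_2$, so Theorem B gives (1)⇒(2). The implication (2)⇒(3) holds because $\mathcal E^*$ has a coatom, by Friedberg's construction of a maximal set [5].

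For (3)⇒(1) we adapt the idea of Shoenfield's theorem [12]. Identify binary strings with numbers, and let $I$ be the set of finite initial segments of $D$. Then $I\equiv_T D$. Let $M$ be a c.e. set such that $M\cap I$ represents a coatom of $\mathcal E^*(I)$. Thus $I\setminus M$ is infinite, and every c.e. set having infinite intersection with $I\setminus M$ almost contains $I\setminus M$.

Let $\ell_e(\sigma)=|W^\sigma_{e,|\sigma|}|$. This function is computable and nondecreasing under extension of $\sigma$, and its limit along $D$ is $|W^D_e|$. Define uniformly c.e. sets
$$V_e=\{\sigma:\text{every proper initial segment }\tau\text{ of }\sigma\text{ with }\ell_e(\tau)=\ell_e(\sigma)\text{ lies in }M\}.$$

If $W^D_e$ is finite, choose $\tau\in I\setminus M$ at which $\ell_e$ has reached its limit. No longer member of $I$ lies in $V_e$, so $V_e\cap I$ is finite.

If $W^D_e$ is infinite, then $\ell_e$ takes infinitely many values on $I\setminus M$. For each such value, the shortest member of $I\setminus M$ with that value lies in $V_e$. Hence $V_e$ almost contains $I\setminus M$.

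It follows that
$$W^D_e\text{ is infinite}\iff I\subseteq^*M\cup V_e.$$
Since $D$ and $I$ are $\Delta^0_2$, the left side is $\Pi^0_3$ and the right side is $\Sigma^0_3$. So the $\Pi^0_2(D)$-complete set $\{e:W^D_e\text{ is infinite}\}$ is $\Delta^0_3$, and $D''\le_T\emptyset''$. ∎

**Proof of Corollary D.** For (a), let $\pi:\overline A\to\omega$ be given by Theorem B, and put $H=A\cup\pi^{-1}[G]$. Then $H$ is c.e., and $W\mapsto\pi[W\setminus A]$ induces an isomorphism $\mathcal L^*(H)\cong\mathcal L^*(G)$.

For (b), one direction is Theorem A. Conversely, by Shoenfield's theorem quoted in the introduction, a c.e. degree that is not low₂ contains a coinfinite c.e. set $A$ such that $\mathcal L^*(A)$ has no coatom. For this set, $\mathcal L^*(A)\not\cong\mathcal E^*$. ∎

### Sharpness

*The complexity of the isomorphism.* Suppose $W_e\cup A\mapsto W_{f(e)}$ induces an isomorphism $\mathcal L^*(A)\cong\mathcal E^*$, with $f\le_T\emptyset'$. Then $\mathrm{Fin}_A=\{e:W_{f(e)}\text{ is finite}\}$ is $\Sigma^0_2$. By [4], every nonlow c.e. degree contains a c.e. set $A$ for which $\mathrm{Fin}_A$ is not $\Sigma^0_2$. In particular, there are low₂ such sets. So the $\Delta^0_3$ index maps of Theorem B cannot in general be made $\Delta^0_2$, even in the setting of Theorem A.

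*The $\Sigma^0_2$ hypothesis.* Jockusch and Stephan [7] proved that there is a low₂ cohesive set $C$. For this set, $\mathcal E^*(C)$ has two elements. So the hypothesis that $C$ is $\Sigma^0_2$ cannot be omitted from Theorem B.

## References

1. P. Cholak, *Automorphisms of the lattice of recursively enumerable sets*, Mem. Amer. Math. Soc. 113 (1995), no. 541.
2. P. Cholak, *Some recent research directions in the computably enumerable sets*, arXiv:1312.5979.
3. P. Cholak, R. Downey and N. Greenberg, *Low₂ computably enumerable sets have hyperhypersimple supersets*, arXiv:2412.01939.
4. R. Downey, C. Jockusch and P. Schupp, *Asymptotic density and computably enumerable sets*, J. Math. Log. 13 (2013); arXiv:1307.0040.
5. R. Friedberg, *Three theorems on recursive enumeration*, J. Symbolic Logic 23 (1958), 309–316.
6. L. Harrington and R. Soare, *The $\Delta^0_3$-automorphism method and noninvariant classes of degrees*, J. Amer. Math. Soc. 9 (1996), 617–666.
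7. C. Jockusch and F. Stephan, *A cohesive set which is not high*, Math. Logic Quart. 39 (1993), 515–530.
8. A. Lachlan, *Degrees of recursively enumerable sets which have no maximal supersets*, J. Symbolic Logic 33 (1968), 431–443.
9. A. Lachlan, *On the lattice of recursively enumerable sets*, Trans. Amer. Math. Soc. 130 (1968), 1–37.
10. W. Maass, *Characterization of recursively enumerable sets with supersets effectively isomorphic to all recursively enumerable sets*, Trans. Amer. Math. Soc. 279 (1983), 311–336.
11. D. Martin, *Classes of recursively enumerable sets and degrees of unsolvability*, Z. Math. Logik Grundlagen Math. 12 (1966), 295–310.
12. J. Shoenfield, *Degrees of classes of RE sets*, J. Symbolic Logic 41 (1976), 695–696.
13. R. Soare, *Automorphisms of the lattice of recursively enumerable sets. Part I: Maximal sets*, Ann. of Math. 100 (1974), 80–120.
14. R. Soare, *Automorphisms of the lattice of recursively enumerable sets. Part II: Low sets*, Ann. Math. Logic 22 (1982), 69–107.
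15. X. Zhao, *Almost-everywhere computation of weak generics relative to r.e. sets*, arXiv:2609.17994.
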